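\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
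\newcommand{\cX}{\mathcal{X}}

\title[Alternating quotients of mapping class groups]{Alternating Quotients of Mapping Class Groups\\ in Every Genus at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K20. Secondary 20B15, 20E26, 57M10}
\keywords{Mapping class group, representation variety, alternating group, handlebody, random Heegaard splitting}

\begin{document}

\begin{abstract}
We prove that, for every genus $g\geq 3$ and every prime power $q\geq 11$, the mapping class group of a closed surface acts as the full alternating group on an orbit of $\PSL_2(q)$-covers. As $q$ grows, this orbit contains almost all the covers that lift to $\SL_2(q)$. This is the counterpart for surfaces of Gilman's theorem on automorphisms of free groups. It follows that the mapping class group is residually alternating in every genus $g\geq 3$, and that the $\PSL_2(p)$-covers of a random Heegaard splitting of fixed genus obey a Poisson law.
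\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g$, with fundamental group $\pi$, and let $Q$ be a non-abelian finite simple group. The connected regular covers of $\Sigma_g$ with deck group isomorphic to $Q$ form a finite set $\cX_g(Q)$, the set of epimorphisms $\rho:\pi\to Q$ modulo $\Aut(Q)$. It is the finite analogue of a character variety, and it is permuted by the mapping class group $\Mod_g$. The resulting permutation groups are the monodromy groups of the moduli spaces of curves with non-abelian level structure. They also govern the finite covers of $3$-manifolds of Heegaard genus $g$.

For free groups, these actions were described by Gilman \cite{Gilman} in 1977. He showed that, for $n\geq3$ and every prime $p\geq5$, the group $\Out(F_n)$ permutes the normal subgroups with quotient $\PSL_2(p)$ as the full alternating or symmetric group. Thus alternating and symmetric quotients separate the elements of $\Out(F_n)$. His methods were extended by Evans \cite{Evans}. The survey \cite{Lubotzky} describes the later developments and the parallel questions for surfaces.

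For surfaces, the closest result is due to Dunfield and Thurston \cite[Section 7]{DT}. They proved that, if $Q$ is fixed and $g$ is large in terms of $Q$, then $\Mod_g$ acts on each of its orbits in $\cX_g(Q)$ as the alternating group. They deduced that, as $g\to\infty$, the number of $Q$-covers of a random Heegaard splitting becomes Poisson distributed with mean $|H_2(Q,\ZZ)|/|\Out(Q)|$. The large genus limit was later determined for all finite groups by Sawin and Wood \cite{SW}. For a given surface, however, the theorem of Dunfield and Thurston covers only finitely many groups $Q$.

In fixed genus, the group $\Mod_g$ is residually finite \cite{Grossman}, and quantum representations provide infinitely many simple quotients of Lie type (see \cite{MR} and \cite{DGS}). The action on $\PSL_2(p)$-covers has been studied mainly for the smallest punctured surfaces. For the punctured torus it is the action on Markoff triples, whose transitivity is the subject of \cite{BGS}, \cite{Chen} and \cite{Martin}, and the four-punctured sphere is treated in \cite{KN}. Meiri and Puder \cite{MP} proved that the action on the main orbit of Markoff triples, taken up to signs, is alternating or symmetric for most primes.

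In this paper we obtain the analogue of Gilman's alternating action for every closed surface of genus at least three. Let $\cO_g(q)\subseteq\cX_g(\PSL_2(q))$ consist of the composites of two epimorphisms
$$\pi\longrightarrow F_g\longrightarrow\PSL_2(q)$$
such that the images of some $g-1$ of the free generators of $F_g$ already generate $\PSL_2(q)$. When $q$ is prime, these are exactly the covers that extend over some handlebody bounded by $\Sigma_g$.

\begin{thm}\label{thm:main}
Let $g\geq3$ and let $q\geq11$ be a prime power. Then $\cO_g(q)$ is an orbit of $\Mod_g$, and the image of $\Mod_g$ in its symmetric group is $\Alt(\cO_g(q))$.

Moreover, for fixed $g$ and $q\to\infty$, a proportion $1-o(1)$ of all homomorphisms $\pi\to\SL_2(q)$ induce an element of $\cO_g(q)$.
\end{thm}

Section \ref{sec:prelim} collects the facts that we need about handlebodies and about $\PSL_2(q)$. The core of the proof is Section \ref{sec:prim}, where we show that the action is primitive. We compare a cover that extends over a fixed handlebody with an arbitrary cover in the same block. The cycle lengths of Dehn twists force the second cover to be unipotent on a large family of curves. After cutting the surface along the meridians, this forces it to be trivial on one of them, and sliding the corresponding handle then shows that the two covers agree. The use of a redundant generator goes back to \cite{Gilman}. Cycle lengths of twists were used in \cite{MP} to study blocks and to identify the group in the Markoff case.

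In Section \ref{sec:alt} we identify the permutation group by a theorem of Guest and Spiga \cite{GS}, and we compute the size of the orbit by gluing handles one at a time. The proof relies on the classification of finite simple groups through the results that we cite.

Section \ref{sec:appl} contains two applications. First, $\Mod_g$ is residually alternating for every $g\geq3$ (Corollary \ref{cor:res}), which is false for $g=1,2$. Second, the Poisson law of Dunfield and Thurston holds in each fixed genus $g\geq3$ for the groups $\PSL_2(p)$, as $p\to\infty$ (Corollary \ref{cor:poisson}).

\section{Handlebodies and their covers}\label{sec:prelim}

Throughout, $g\geq3$, $q\geq11$ is a power of a prime $p$, and $Q=\PSL_2(q)$. We use the same letter for an epimorphism and for its class in $\cX_g(Q)$.

\subsection{The handlebody group}

Write
$$\pi=\langle a_1,b_1,\ldots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle,\qquad[a,b]=aba^{-1}b^{-1}.$$
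Let $V$ be the handlebody in which the curves $a_i$ bound discs. The group $F=\pi_1(V)$ is free on the images $t_i$ of the $b_i$. A \emph{meridian} is a simple closed curve that bounds a disc in $V$. The \emph{handlebody group} $\cH\leq\Mod_g$ consists of the mapping classes that extend to $V$. We write $T_c$ for the Dehn twist about $c$. The following facts are standard (see \cite{FM}, \cite{Hensel} and, for the last one, \cite{LR}).
\begin{itemize}
\item[(H1)] The map $\cH\to\Out(F)$ is onto, and its kernel contains the twists about meridians. The group $\cH$ is transitive on non-separating meridians, and it contains elements carrying $b_1$ to each $b_i$.
\item[(H2)] The group $\Mod_g$ is perfect. It is generated by the conjugates of $T_{b_1}$, and also by the $T_{b_i}$ together with the twists about meridians.
\item[(H3)] The kernel of any epimorphism from $\pi$ onto a free group of rank $g$ is a $\Mod_g$-translate of the kernel of $\pi\to F$.
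\end{itemize}

Cutting $\Sigma_g$ along the $a_i$ gives a sphere $P$ with $2g$ holes, in which every simple closed curve is a meridian. Join the holes to a base point by disjoint tails, so that the boundary loops are, in order,
$$a_1,f_1,a_2,f_2,\ldots,a_g,f_g,\qquad f_i=b_ia_i^{-1}b_i^{-1}.$$
The loop $b_i$ leaves along the tail of $f_i$ and returns along the tail of $a_i$. Every subproduct of $a_1f_1\cdots a_gf_g$, taken in this order, is represented by a meridian, namely the boundary of a neighbourhood of the corresponding holes and tails.

Call $m$ \emph{admissible} if it is a subproduct, possibly empty, of $a_2f_2\cdots a_gf_g$. Then the meridian $f_1m$ crosses $b_1$ once. Twisting $b_1$ about $a_1$ and about $f_1m$ produces the simple closed curves in the conjugacy classes
\begin{equation}\label{eq:curves}
(f_1m)^jf_1^{\,i}\,b_1,\qquad i,j\in\ZZ.
\end{equation}

For non-empty $I\subseteq\{1,\ldots,g\}$, the subproduct $f_I=\prod_{i\in I}f_i$ is a non-separating meridian. Cutting $V$ along its disc leaves a handlebody whose fundamental group is conjugate to
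\begin{equation}\label{eq:factor}
F_I=\langle\, t_j,\ t_i^{-1}t_{i'}\ :\ j\notin I,\ i,i'\in I\,\rangle.
\end{equation}
Indeed, this handlebody retracts onto a graph with two vertices, joined by the edges $t_i$ for $i\in I$, and with the loops $t_j$ for $j\notin I$ attached at their common end.

\subsection{The group $\PSL_2(q)$}\label{subsec:group}

Put $d=\gcd(2,q-1)$. We use the following consequences of Dickson's description of the subgroups of $Q$ (see \cite[II.8]{Huppert}).
\begin{itemize}
\item[(Q1)] The order of every element divides one of the pairwise coprime numbers $p$, $(q-1)/d$ and $(q+1)/d$.
\item[(Q2)] There are $q^2-1$ elements of order $p$. The centralizer $U(B)$ of such an element $B$ is the unique Sylow $p$-subgroup containing it. It is abelian, and its normalizer is a Borel subgroup.
\item[(Q3)] The centralizer of an element of order greater than $2$ is a Sylow $p$-subgroup or a cyclic torus. If $q$ is even, every non-trivial element has abelian centralizer. If $q$ is odd, elementary abelian $2$-subgroups have order at most $4$.
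\item[(Q4)] An element $x$ of order $(q+1)/d$ lies in a unique maximal subgroup $D(x)$, which is dihedral of order $2(q+1)/d$.
\item[(Q5)] As $q\to\infty$, a random pair generates $\SL_2(q)$ with probability $1-o(1)$.
\end{itemize}
At least two of the three numbers in (Q1) are odd. We fix odd primes $r_1$ and $r_2$ that divide two different ones. No element of $Q$ has order divisible by $r_1r_2$.

\subsection{The principal orbit}

If $x_1,\ldots,x_g$ generate $Q$, let $[x_1,\ldots,x_g]\in\cX_g(Q)$ be given by $a_i\mapsto1$ and $b_i\mapsto x_i$. The group $\cH$ acts on these points through $\Out(F)$, that is, by Nielsen moves.

\begin{defn}
A non-separating meridian is \emph{redundant} for $[x_1,\ldots,x_g]$ if the handlebody obtained by cutting $V$ along its disc still has fundamental group mapping onto $Q$.
\end{defn}

By (H3), the set $\cO=\cO_g(q)$ is the union of the orbits of the points $[x_1,\ldots,x_g]$ for which some $a_i$ is redundant. The next lemma is the argument of \cite{Evans}.

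\begin{lem}\label{lem:orbit}
The set $\cO$ is a single orbit.
\end{lem}

\begin{proof}
Take two generating tuples, each with a redundant entry. Choose non-trivial elements $u$ and $u'$ among the remaining entries of the first and of the second tuple. By \cite{BGK}, for any two non-trivial elements $u,u'$ of a non-abelian finite simple group $Q$ there is $z$ with $\langle u,z\rangle=\langle u',z\rangle=Q$. Nielsen moves replace the redundant entries by $z$ and then clear the others, giving $(u,z,1,\ldots,1)$ and $(u',z,1,\ldots,1)$. Both are Nielsen equivalent to $(u,z,u',1,\ldots,1)$.
\end{proof}

\begin{rmk}\label{rmk:gilman}
If $q$ is prime, all generating $g$-tuples of $Q$ are Nielsen equivalent \cite{Gilman}. In that case $\cO$ contains every cover that extends over a handlebody.
\end{rmk}

We will work at a convenient point of this orbit.

\begin{lem}\label{lem:base}
There is a point $\rho_0=[x_1,x_2,x_3,1,\ldots,1]\in\cO$ such that $x_1$ has order $p$, every $a_i$ is redundant, and the following holds.
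\begin{itemize}
\item If $q$ is even, then $x_3=x_2x_1$.
\item If $q$ is odd, then $f_I$ is redundant for every non-empty $I\subseteq\{1,2,3\}$.
\end{itemize}
\end{lem}

\begin{proof}
For even $q$, take $x_2$ of order $q+1$, an involution $x_1\notin D(x_2)$, and $x_3=x_2x_1$. Any two of these generate $Q$.

Let $q$ be odd, and let $t\neq0$ be the trace of an element of order $q+1$ in $\SL_2(q)$. Every triple in $\FF_q^3$ has the form $(\tr X,\tr Y,\tr X^{-1}Y)$ with $X,Y\in\SL_2(q)$ (see \cite{Macbeath}). For the triples $(t,t,\pm t)$ we have $\tr[X,Y]=3t^2\mp t^3-2$, which differs from $2$ for at least one sign. With this sign, the images $x_2,x_3\in Q$ of $X,Y$ lie in no common torus, and $x_2$, $x_3$ and $y=x_2^{-1}x_3$ all have order $(q+1)/2$. Hence $x_2$ and $x_3$ generate $Q$, by (Q4). Since $6(q+1)<q^2-1$, there is an element $x_1$ of order $p$ outside the six sets
$$D(x_3),\quad D(x_2),\quad x_2D(x_3),\quad x_3D(x_2),\quad D(y),\quad x_2D(y).$$
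By \eqref{eq:factor} and (Q4), these conditions make $f_I$ redundant for $I=\{2\}$, $\{3\}$, $\{1,2\}$, $\{1,3\}$, $\{2,3\}$ and $\{1,2,3\}$, respectively. Finally, $f_{\{i\}}$ is isotopic to $a_i$, and the $a_i$ with $i>3$ are clearly redundant.
\end{proof}

\section{Primitivity}\label{sec:prim}

Recall that a \emph{block} is a non-empty subset $\cB\subseteq\cO$ whose translates are pairwise equal or disjoint. We denote its stabilizer in $\Mod_g$ by $H$. A mapping class that sends some point of $\cB$ into $\cB$ lies in $H$. Moreover, $T_c^n$ fixes $\rho$ whenever $\rho(c)^n=1$. Therefore
\begin{equation}\label{eq:period}
\min\{n>0:T_c^n\in H\}\quad\text{divides the order of $\rho(c)$ for every $\rho\in\cB$.}
\end{equation}

\subsection{Blocks and redundant meridians}\label{subsec:blocks}

In this subsection, $x_2,\ldots,x_g$ denote generators of $Q$. Put
$$F'=\langle t_2,\ldots,t_g\rangle,\qquad\cE=\{[y,x_2,\ldots,x_g]:y\in Q\}\subseteq\cO.$$
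The parameter $y$ identifies $\cE$ with $Q$.

\begin{lem}\label{lem:two}
A block that contains two points of $\cE$ is the whole of $\cO$.
\end{lem}

\begin{proof}
The automorphisms $t_1\mapsto wt_1w'$, with $w,w'\in F'$, act on $\cE\cong Q$ by arbitrary left and right translations. This action is primitive because $Q$ is simple. Hence $\cE\subseteq\cB$.

It follows that $H$ contains the kernel of $\cH\to\Out(F)$. For $j\geq2$, it contains the lifts of
$$t_1\mapsto t_1^{-1},\qquad t_1\mapsto t_1t_j,\qquad t_1\mapsto t_jt_1,$$
because these preserve $\cE$. It also contains the lifts of $t_j\mapsto t_jt_1$ and $t_j\mapsto t_1t_j$, because these fix $[1,x_2,\ldots,x_g]$. The remaining Nielsen transvections are commutators of those listed, so $\cH\leq H$. Finally, $T_{b_1}$ fixes $[1,x_2,\ldots,x_g]$ and thus lies in $H$. By (H1) and (H2) we get $H=\Mod_g$.
\end{proof}

\begin{lem}\label{lem:order}
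Let $\cB\neq\cO$ be a block containing $\rho=[x_1,\ldots,x_g]$, where $x_1$ has prime order $r$. If $r=2$, assume also that $x_3=x_2x_1$. Then $T_{b_1}\notin H$. Consequently, $r$ divides the order of $\sigma(b_1)$ for every $\sigma\in\cB$.
\end{lem}

\begin{proof}
The last assertion follows from the first by \eqref{eq:period}. Suppose that $T_{b_1}\in H$. Observe that all twists about meridians fix $\rho$, and so lie in $H$.

Let $r$ be odd. The restriction of $\rho$ to the first handle factors through the homology of that handle, on which $(T_{a_1}T_{b_1})^3$ acts as $-1$. Hence $\cB$ contains $[x_1^{-1},x_2,\ldots,x_g]$, contradicting Lemma \ref{lem:two}.

Let $r=2$, and slide the hole $a_3$ once over the first handle, parallel to $b_1$. This is an element of $\cH$ inducing $t_3\mapsto t_3t_1^{\pm1}$. Up to a twist about $a_3$, it equals $(T_{b_1}T_c^{-1})^{\pm1}$, where $b_1$, $c$ and $a_3$ bound a pair of pants. Both $b_1$ and $c$ come from simple arcs in $P$ joining the holes $f_1$ and $a_1$. Two such arcs with the same endpoints differ by a mapping class of $P$, which is a product of twists about meridians. So $T_c\in H$, and the slide lies in $H$. Thus $\cB$ contains
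$$\rho'=[x_1,x_2,x_2,x_4,\ldots,x_g].$$
Let $N$ and $N'$ be the kernels of $\rho$ and $\rho'$ on $F'$. Then $N$ is a maximal normal subgroup and $t_2^{-1}t_3\in N'\setminus N$, so $NN'=F'$. The elements $w\in F'$ for which the lifts of $t_1\mapsto t_1w$ lie in $H$ form a subgroup. It contains $N$ and $N'$, so it is $F'$. Hence $\cE\subseteq\cB$, contradicting Lemma \ref{lem:two} again.
\end{proof}

The next statement reduces primitivity to finding a single curve.

\begin{prop}\label{prop:kill}
Let $\cB\neq\cO$ be a block, and let $\rho,\sigma\in\cB$, where $\rho$ extends over $V$. If $\sigma$ is trivial on a meridian that is redundant for $\rho$, then $\sigma=\rho$.
\end{prop}

\begin{proof}
By (H1), we may assume that the meridian is $a_1$ and that $\rho=[x_1,\ldots,x_g]$ with $x_2,\ldots,x_g$ generating $Q$. Both $\rho$ and $\sigma$ factor through
$$\pi/\langle\!\langle a_1\rangle\!\rangle=\langle b_1\rangle*\pi',$$
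where $\pi'$ is the fundamental group of the surface of genus $g-1$ obtained by surgery along $a_1$. Given $w\in\pi'$, drag one end of the first handle around a loop representing $w$. This gives a mapping class that induces $b_1\mapsto b_1w$ and the identity on $\pi'$.

Let $N$ and $N'$ be the kernels of $\rho$ and $\sigma$ on $\pi'$. Suppose that $N'\not\subseteq N$. Then $\rho(N')=Q$, so for $i=1,2$ there is $w_i\in N'$ such that $x_1\rho(w_i)$ has order $r_i$. The corresponding mapping class fixes $\sigma$, so $\cB$ contains $[x_1\rho(w_i),x_2,\ldots,x_g]$. By Lemma \ref{lem:order}, both $r_1$ and $r_2$ divide the order of $\sigma(b_1)$, which is impossible.

Hence $N'\subseteq N$, and equality holds because $[\pi':N']\leq|Q|=[\pi':N]$. After composing with an automorphism of $Q$, the map $\sigma$ agrees with $\rho$ on $\pi'$. Thus $\sigma\in\cE$, and Lemma \ref{lem:two} gives $\sigma=\rho$.
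\end{proof}

\subsection{Unipotent curves}\label{subsec:unip}

We now produce the meridian. We start with an elementary computation.

\begin{lem}\label{lem:coset}
Let $q$ be odd, and let $B,E\in Q$ be such that $E^jB$ has order $p$ for every $j\in\ZZ$. Then either $E\in U(B)$, or $E$ is an involution that does not normalize $U(B)$.
\end{lem}

\begin{proof}
If $E$ normalizes $U(B)$, then $EB$ is an element of order $p$ in the Borel subgroup containing $B$, so $E\in U(B)$. Otherwise, lift to $\SL_2(q)$ with $\tr B=2$. Then
$$2\tr E=\tr(EB)+\tr(E^{-1}B)\in\{0,\pm4\}.$$
If $\tr E\neq0$, we can choose the lift with $\tr E=2$. In that case $\tr(E^jB)=2+sj$, where $s\neq0$ because $E$ and $B$ have different fixed lines. This takes $p\geq3$ values, whereas only $\pm2$ are allowed. So $\tr E=0$.
\end{proof}

\begin{prop}\label{prop:find}
Let $\rho_0$ be as in Lemma \ref{lem:base}, and let $\cB\neq\cO$ be a block containing it. Every $\sigma\in\cB$ is trivial on some meridian that is redundant for $\rho_0$.
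\end{prop}

\begin{proof}
Suppose not. In particular, $\sigma(a_i)\neq1$ and $\sigma(f_i)\neq1$ for every $i$. Put $A=\sigma(f_1)$ and $B=\sigma(b_1)$, and let $M$ stand for $\sigma(m)$, with $m$ any admissible word. The elements $A$, $B$, $\sigma(a_i)$ and $\sigma(b_i)$, for $i\geq2$, generate $Q$.

Twists about meridians preserve $\cB$. Applying Lemma \ref{lem:order} and (Q1) to the translates of $\sigma$ under these twists, we find from \eqref{eq:curves} that
\begin{equation}\label{eq:key}
(AM)^jA^iB\quad\text{has order $p$, for all $i,j\in\ZZ$ and all $M$.}
\end{equation}
We will use that if conjugation by some element inverts $M$, $M'$ and $MM'$, then $M$ and $M'$ commute. By \eqref{eq:key} and Lemma \ref{lem:coset}, there are three cases.

\smallskip
\emph{Case 1: $q$ is even.} Put $C_i=A^iBA$. Conjugating \eqref{eq:key}, for $j=0$ and $j=1$, shows that $C_i$ and $MC_i$ are involutions. So each $C_i$ inverts every $M$. Hence the elements $\sigma(a_i)$ and $\sigma(f_i)$, for $i\geq2$, commute with one another. By (Q3) they have the same centralizer $S$, which is abelian and non-trivial. For $i\geq2$, the element $\sigma(b_i)$ conjugates $\sigma(a_i)^{-1}$ to $\sigma(f_i)$, so it normalizes $S$. The $C_i$ also normalize $S$, and therefore so do $A=C_1C_0^{-1}$ and $B=C_0A^{-1}$. Thus $S$ is normal in $Q$, a contradiction.

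\smallskip
\emph{Case 2: $q$ is odd and $A\in U=U(B)$.} By \eqref{eq:key}, the element $A^i(BAM)$ has order $p$ for every $i$. Since $A$ has order $p$, Lemma \ref{lem:coset} gives $A\in U(BAM)$. Hence $BAM\in U$, and so $M\in U$. In particular, $\sigma(a_i)$ and $\sigma(f_i)$ are non-trivial elements of $U$ for $i\geq2$, so $\sigma(b_i)$ normalizes $U$. Thus $U$ is normal in $Q$, a contradiction.

\smallskip
\emph{Case 3: $q$ is odd and $A$ is an involution that does not normalize $U(B)$.} Here $U(AB)\neq U(B)$. Apply Lemma \ref{lem:coset} to $E=AM$, first with $B$ and then with $AB$. Since $U(B)\cap U(AB)=1$, we get $(AM)^2=1$. So $A$ inverts every $M$, and the non-trivial elements $M_2=\sigma(f_2)$ and $M_3=\sigma(f_3)$ commute.

We claim that $M_2$ and $M_3$ are involutions. Otherwise, let $S$ be the centralizer of one of them of order greater than $2$. It contains both and is normalized by $A$, so $S\neq U(B)$.

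There are at most two elements $X\in S$ for which $X^{-1}B$ has order $p$. To see this, lift to $\SL_2(q)$ and use (Q3). If $S$ is a Sylow $p$-subgroup, then $\tr(X^{-1}B)$ is a non-constant affine function on $S\cong\FF_q$, and it must equal $\pm2$. If $S$ is a torus, then $\tr(X^{-1}B)=\alpha u+\beta u^{-1}$ in terms of an eigenvalue $u$ of $X$, where $\alpha+\beta=\tr B\neq0$. One lift of $X$ must satisfy $\alpha u+\beta u^{-1}=2$, which has at most two solutions.

On the other hand, $M^{-1}B=(AM)AB$ has order $p$ for every $M$, by \eqref{eq:key}. So the set $\{1,M_2,M_3,M_2M_3\}$ has at most two elements. This forces $M_2=M_3$ and $M_2^2=1$, and the claim follows.

Now $\sigma(f_1)$, $\sigma(f_2)$ and $\sigma(f_3)$ are commuting involutions. By (Q3), we have $\sigma(f_I)=1$ for some non-empty $I\subseteq\{1,2,3\}$. But $f_I$ is redundant for $\rho_0$, a contradiction.
\end{proof}

By Propositions \ref{prop:kill} and \ref{prop:find}, the only blocks containing $\rho_0$ are $\{\rho_0\}$ and $\cO$. Together with Lemma \ref{lem:orbit}, this proves the following result.

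\begin{thm}\label{thm:prim}
The action of $\Mod_g$ on $\cO_g(q)$ is primitive.
\end{thm}

\section{The permutation group and its degree}\label{sec:alt}

\subsection{Identification of the group}

A cycle of a permutation is \emph{regular} if its length is the order of the permutation.

\begin{thm}[Guest--Spiga \cite{GS}]\label{thm:GS}
Let $\Gamma$ be a finite primitive group on a set $\Omega$, containing an element with no regular cycle. Then there are $n\geq5$, $\ell\geq1$ and $1\leq k\leq n/2$ such that $\Omega=\Delta^\ell$, where $\Delta$ is the set of $k$-subsets of $\{1,\ldots,n\}$, and
$$\Alt(n)^\ell\leq\Gamma\leq\Sym(n)\wr\Sym(\ell)$$
in the product action.
\end{thm}

Let $\Gamma$ be the image of $\Mod_g$ in $\Sym(\cO)$, and let $T\in\Gamma$ be the image of $T_{b_1}$. The length of each cycle of $T$ divides the order of an element of $Q$. Lemma \ref{lem:order}, applied to blocks with one point, shows that $T$ has cycles of lengths $r_1$ and $r_2$. Hence $T$ has no regular cycle, and Theorem \ref{thm:GS} applies. We show that $k=\ell=1$.

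Let $\alpha_1$ and $\alpha_2$ be powers of $T$ of orders $r_1$ and $r_2$. Their supports in $\cO$ are disjoint, since no cycle of $T$ has length divisible by $r_1r_2$. An element of the wreath product that permutes the coordinates non-trivially moves a proportion at least $1-1/|\Delta|$ of the points. Every non-trivial element moves a proportion at least $2/|\Delta|$. So $\alpha_1$ and $\alpha_2$ lie in $\Sym(n)^\ell$. Having disjoint supports, they cannot act non-trivially on different coordinates. Thus both act on just one coordinate, say the first.

Since $T$ commutes with $\alpha_1$, it has the form $(T',T'')$ on $\Delta\times\Delta^{\ell-1}$. The permutation $T'$ has a cycle of length divisible by $r_i$, for $i=1,2$. Suppose that $T''$ has a cycle of length divisible by a prime $s$. Then, for $i=1,2$, some cycle of $T$ has length divisible by both $r_i$ and $s$. So $s$ divides two of the numbers in (Q1), which is absurd. Hence $T''=1$ and $T\in\Sym(n)^\ell$. The conjugates of $T$ generate $\Gamma$, so $\Gamma\leq\Sym(n)^\ell$, and primitivity gives $\ell=1$.

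Suppose that $k\geq2$. If some $i\in\{1,\ldots,n\}$ is moved by both $\alpha_1$ and $\alpha_2$, take a $k$-subset containing $i$ but neither $\alpha_1(i)$ nor $\alpha_2(i)$. Otherwise, let $i_1$ and $i_2$ be moved by $\alpha_1$ and $\alpha_2$ respectively, and take a $k$-subset containing $i_1$ and $i_2$ but neither $\alpha_1(i_1)$ nor $\alpha_2(i_2)$. Such subsets exist because $2\leq k\leq n-2$. In both cases we obtain a point of $\cO$ moved by $\alpha_1$ and by $\alpha_2$, a contradiction.

Therefore $\Gamma$ contains $\Alt(\cO)$. As $\Mod_g$ is perfect, we have proved the first part of Theorem \ref{thm:main}.

\begin{thm}\label{thm:alt}
For all $g\geq3$ and $q\geq11$, the group $\Mod_g$ acts on $\cO_g(q)$ as the full alternating group.
\end{thm}

\subsection{A single handle}

Put $G=\SL_2(q)$ and let $q\to\infty$. An element of $G$ is \emph{regular} if its trace is not $\pm2$. Regular elements with the same trace are conjugate, and their centralizers have order $q\pm1$. For $Z\in G$, let
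$$\cC(Z)=\{(A,B)\in G^2:[A,B]=Z\}.$$
The two twists of a handle act on $\cC(Z)$ by $(A,B)\mapsto(A,BA)$ and $(A,B)\mapsto(AB,B)$. We call the orbits of the group that they generate \emph{handle orbits}. As in \cite{BGS}, we connect points through elements of maximal order.

\begin{lem}\label{lem:handle}
For regular $Z$ we have $|\cC(Z)|=q^3+O(q^2)$. Moreover, there are handle orbits $\cM(Z)\subseteq\cC(Z)$, one for each regular $Z$, whose union has density $1-o(1)$ in $G^2$.
\end{lem}

\begin{proof}
Let $W(Z)$ be the three-dimensional space of matrices $A$ with $\tr(Z^{-1}A)=\tr A$. If $(A,B)\in\cC(Z)$, then $A\in W(Z)$ and $B\in W(Z^{-1})$. Over $\overline{\FF}_q$, write $Z=\mathrm{diag}(\mu,\mu^{-1})$ with $\mu\neq\pm1$. The two spaces are given by $A_{11}=\mu A_{22}$ and $B_{22}=\mu B_{11}$, and on them
$$AB-ZBA=\bigl((1-\mu)A_{11}B_{11}+A_{12}B_{21}-\mu A_{21}B_{12}\bigr)\,\mathrm{diag}(1,-\mu^{-1}).$$
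The scalar factor is a non-degenerate bilinear form. So $[A,B]=Z$ is the incidence relation between points and lines of a projective plane over $\FF_q$, in which each point or line comes from at most two elements of $G$.

The elements of $W(Z)\cap G$ with trace $t$ form a conic, with equation $A_{12}A_{21}=\mu t^2/(1+\mu)^2-1$. It has $O(q)$ points, and $q\pm1$ points for all but at most two values of $t$. Given $A$, the solutions $B$ of $BAB^{-1}=Z^{-1}A$ form a coset of its centralizer or the empty set. There are $q\pm1$ of them if $A$ is regular, and at most $2q$ otherwise. This proves the first assertion.

Call an element \emph{primitive} if it has order $q-1$, so that it generates its centralizer. The traces of primitive elements form a set $Y\subseteq\FF_q$ of density $\delta=\varphi(q-1)/2q=q^{-o(1)}$. Consider the bipartite incidence graph between the primitive elements of $W(Z)$ and those of $W(Z^{-1})$. Each side has $q^{2-o(1)}$ vertices. The pairs in $\cC(Z)$ that share a primitive entry lie in one handle orbit. Hence the same holds for all pairs having an entry in a given component of the graph.

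The incidence matrix of a projective plane has second singular value $\sqrt q$. So if $a$ points and $b$ lines have no incidence, then $ab\leq q(q+1)^2$. In particular, any two sets of $n_0=\lceil4q^{3/2}\rceil$ vertices on opposite sides of our graph are joined by an edge. The components therefore cannot be divided into two families with at least $n_0$ vertices $B$ each, since one of the families would contain half of the vertices $A$. It follows that one component contains all but fewer than $n_0$ of the vertices $B$. Let $\cM(Z)$ be the corresponding handle orbit. Summing over regular $Z$, only $O(q^{11/2})$ pairs with $B$ primitive lie in $\cC(Z)\setminus\cM(Z)$.

It remains to pass from primitive $B$ to arbitrary $B$. By the divisor bound, almost every $A\in G$ is regular of order $n\geq\sqrt q$. Fix such an $A$ and write $A^j=u_j+v_jA$, so that
$$\tr(BA^j)=u_j\tr B+v_j\tr(BA).$$
Among the $n$ vectors $(u_j,v_j)$, each is proportional to at most one other. If $(\xi,\eta)$ is uniform in $\FF_q^2$, pairwise independence shows that the number of $j$ modulo $n$ with $u_j\xi+v_j\eta\in Y$ has mean $\delta n$ and variance at most $2\delta n$. So it is smaller than $\delta n/2$ with probability at most $8/\delta n=o(1)$. Each value of $(\tr B,\tr BA)$ comes from at most $2q$ elements $B$.

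Thus, for almost every pair $(A,B)$, a proportion at least $\delta/2$ of the elements $BA^j$ are primitive. The number of such pairs in the union of the sets $\cC(Z)\setminus\cM(Z)$ is $O(q^{11/2}/\delta)=o(q^6)$. By the first assertion, almost every pair has a regular commutator, and the lemma follows.
\end{proof}

\subsection{Gluing handles}

Two handles can be merged by means of the identity
\begin{equation}\label{eq:merge}
[x,y]\,[yxy^{-1},z]=[x,zy].
\end{equation}

\begin{lem}\label{lem:merge}
For all but $o(q^6)$ pairs $(Z,Z')\in G^2$, there are $x,y,z\in G$ with
$$(x,y)\in\cM(Z),\qquad(yxy^{-1},z)\in\cM(Z'),\qquad(x,zy)\in\cM(ZZ').$$
For all but $o(q^3)$ elements $Z\in G$, there is a generating pair $(A,B)\in\cM(Z)$ with $(B,A)\in\cM(Z^{-1})$.
\end{lem}

\begin{proof}
If $(x,y,z)$ is uniform in $G^3$, each of the three pairs is uniform in $G^2$. By Lemma \ref{lem:handle}, only $o(q^9)$ triples have one of these pairs outside the orbits $\cM$. By \eqref{eq:merge}, it suffices to show that almost every $(Z,Z')$ equals $([x,y],[yxy^{-1},z])$ for at least $(1-o(1))q^3$ triples.

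Put $w=yxy^{-1}$, so that $x=Zw$. Every regular $w$ with $\tr(Zw)=\tr w=\tr(Z'^{-1}w)$ gives $(q+O(1))^2$ triples. These trace conditions say that $w$ is orthogonal, for the trace form, to the span $L$ of $Z-1$ and $Z'^{-1}-1$. The rational map $Z\mapsto[Z-1]$ from $\SL_2$ to $\mathbb{P}^3$ is dominant, because $\det(1+cX)=1$ for $c=-\tr X/\det X$. So, outside a proper subvariety of bounded degree, $L$ is a plane that does not contain $1$ and on which the determinant is non-degenerate. Then the determinant is non-degenerate on $L^\perp$, and the trace is a non-zero linear form there. Hence $L^\perp\cap G$ contains $q+O(1)$ regular elements, as required.

For the second assertion, almost every pair $(A,B)$ generates $G$, by (Q5), and both $(A,B)$ and $(B,A)$ lie in the orbits $\cM$. By the first part of Lemma \ref{lem:handle}, the commutators of these pairs cover almost all of $G$.
\end{proof}

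Fix $g$. The Frobenius--Mednykh formula \cite{Mednykh} expresses the number of representations through the eigenvalues of the operator that attaches a handle. Since $G$ has $O(q)$ irreducible characters, and the non-trivial ones have degree at least $(q-1)/2$, it gives
\begin{equation}\label{eq:frob}
|\Hom(\pi,G)|=|G|\sum_\chi\Bigl(\frac{|G|}{\chi(1)}\Bigr)^{2g-2}=(1+o(1))\,|G|^{2g-1}.
\end{equation}

Let $(A_1,B_1,\ldots,A_g,B_g)$ be a uniformly random representation, and put $Z_i=[A_i,B_i]$ and $R_i=Z_1\cdots Z_i$. By \eqref{eq:frob} and Lemma \ref{lem:handle}, the law of $(Z_1,\ldots,Z_{g-1})$ is within $o(1)$ of the uniform law on $G^{g-1}$, in total variation. Given these commutators, each $(A_i,B_i)$ is uniform in $\cC(Z_i)$. Hence, with probability $1-o(1)$:
\begin{itemize}
\item $(A_i,B_i)\in\cM(Z_i)$ for every $i$;
\item the first conclusion of Lemma \ref{lem:merge} holds for $(R_i,Z_{i+1})$, for $1\leq i\leq g-2$;
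\item the second conclusion holds for $R_{g-1}=Z_g^{-1}$.
\end{itemize}

Call a representation of $\pi_1(\Sigma_h)$ \emph{standard} if it factors through an epimorphism onto $F_h$, with two of the free generators mapping to generators of $G$. This property is invariant under mapping classes. We claim that, when the three conditions above hold, every tuple in
$$\cM(R_i)\times\cM(Z_{i+1})\times\cdots\times\cM(Z_g)$$
is a standard representation in genus $h=g-i+1$, for $1\leq i\leq g-1$. All these tuples are related by twists, so it is enough to check one of them.

We argue by descending induction on $i$. For $i=g-1$, take the tuple $(A,B,B,A)$ given by Lemma \ref{lem:merge}. For $i<g-1$, take a tuple beginning with $(x,y,yxy^{-1},z)$ as in that lemma. It factors through the epimorphism
$$\pi_1(\Sigma_h)\longrightarrow\pi_1(\Sigma_{h-1})*\langle t\rangle,\qquad(a_1,b_1,a_2,b_2)\longmapsto(a,\,t,\,tat^{-1},\,bt^{-1}),$$
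where $(a,b)$ is the first handle of $\Sigma_{h-1}$ and the other handles are unchanged. The induced representation of $\pi_1(\Sigma_{h-1})$ begins with $(x,zy)\in\cM(R_{i+1})$, so it is standard. Hence so is our tuple.

For $i=1$, this says that almost every representation of $\pi$ is standard. Since $g\geq3$, a standard representation induces an element of $\cO_g(q)$. Each element of $\cO_g(q)$ is induced by exactly $d^{2g}|\Aut(Q)|$ representations into $G$. With \eqref{eq:frob}, this completes the proof of Theorem \ref{thm:main}, in the following form.

\begin{thm}\label{thm:size}
For fixed $g\geq3$ and $q\to\infty$, a proportion $1-o(1)$ of the homomorphisms $\pi\to\SL_2(q)$ induce an element of $\cO_g(q)$. In particular,
$$|\cO_g(q)|=(1+o(1))\,\frac{|Q|^{2g-1}}{d\,|\Aut(Q)|}.$$
\end{thm}

\section{Some applications}\label{sec:appl}

\subsection{Residual properties}

\begin{cor}\label{cor:res}
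Let $g\geq3$. Every non-trivial element of $\Mod_g$ has non-trivial image in $\Alt(\cO_g(p))$ for all sufficiently large primes $p$. In particular, $\Mod_g$ is fully residually alternating, and so is each of its non-trivial normal subgroups.
\end{cor}

\begin{proof}
Let $\phi$ be an automorphism of $\pi$ representing a non-trivial mapping class. For $g\geq3$, the group $\Mod_g$ acts faithfully on Teichm\"uller space, whose points are determined by their marked length spectra (see \cite{FM}). Fuchsian representations lift to $\SL_2$. So there is $\gamma\in\pi$ such that
$$f(\rho)=(\tr\rho(\phi(\gamma)))^2-(\tr\rho(\gamma))^2$$
does not vanish identically on $\Hom(\pi,\SL_2(\mathbb{C}))$. This variety is irreducible of dimension $6g-3$ (see \cite{RBC}). Hence $f$ vanishes at only $O(p^{6g-4})$ points of $\Hom(\pi,\SL_2(p))$.

By \eqref{eq:frob} and Theorem \ref{thm:size}, for large $p$ some representation with $f\neq0$ induces an element of $\cO_g(p)$. Since $\Aut(\PSL_2(p))=\PGL_2(p)$ preserves squares of traces, this element is moved by $\phi$. The remaining assertions follow from Theorem \ref{thm:alt} and the simplicity of the alternating groups.
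\end{proof}

\begin{rmk}
The corollary applies to the Torelli group and to every term of the Johnson filtration. The range of genera is optimal. For $g=1,2$, the hyperelliptic involution is central, so it dies in every alternating quotient of $\Mod_g$.
\end{rmk}

\subsection{Random Heegaard splittings}

We use the model of \cite{DT}. Fix a finite symmetric generating set of $\Mod_g$ containing the identity, and let $\phi_L$ be the random walk after $L$ steps. Let $M_L$ be obtained by gluing two copies of $V$ along $\phi_L$. Denote by $X_{p,L}$ the number of normal subgroups of $\pi_1(M_L)$ with quotient isomorphic to $\PSL_2(p)$.

\begin{cor}\label{cor:poisson}
Fix $g\geq3$. As $L\to\infty$, any finitely many of the variables $X_{p,L}$, for primes $p\geq11$, converge in law to independent variables $X_p$. As $p\to\infty$, the law of $X_p$ tends to the Poisson law of mean $1$. In particular, the limiting probability of having a $\PSL_2(p)$-cover tends to $1-e^{-1}$.
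\end{cor}

\begin{proof}
Let $S_p$ be the set of $\PSL_2(p)$-covers that extend over $V$. Then $X_{p,L}=|S_p\cap\phi_LS_p|$, and $S_p\subseteq\cO_g(p)$ by Remark \ref{rmk:gilman}.

By (Q1) and Lemma \ref{lem:order}, the largest prime dividing the order of $T_{b_1}$ on $\cO_g(p)$ is $p$. So the epimorphisms $\Mod_g\to\Alt(\cO_g(p))$ have distinct kernels. Their targets are non-abelian simple groups, and therefore $\Mod_g$ maps onto any finite product of them. The random walk equidistributes in this product, which gives the first assertion.

Put $h=|S_p|$ and $n=|\cO_g(p)|$. The limit $X_p$ is the size of the intersection of $S_p$ with a uniformly random $h$-subset of $\cO_g(p)$. Its $k$-th factorial moment is
$$\frac{\bigl(h(h-1)\cdots(h-k+1)\bigr)^2}{n(n-1)\cdots(n-k+1)}.$$
By (Q5), we have $h=(1+o(1))|Q|^g/|\Aut(Q)|$. Since $|\Aut(Q)|=2|Q|$, Theorem \ref{thm:size} gives $h^2/n\to1$. Thus every factorial moment tends to $1$.
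\end{proof}

\subsection{Concluding remarks}

Theorem \ref{thm:main} describes one orbit. The arguments above do not classify the remaining covers, namely those that do not lift to $\SL_2(q)$ and a vanishing proportion of those that do.

On the other hand, the orbit $\cO$ is defined for every non-abelian finite simple group, with the same proof of Lemma \ref{lem:orbit}. Apart from simplicity, Section \ref{subsec:blocks} only uses the existence of the primes $r_1$ and $r_2$. The main use of the geometry of $\PSL_2(q)$ is in Section \ref{subsec:unip}, where information on the orders of elements is turned into a curve with trivial monodromy. This suggests that the genus in the theorem of Dunfield and Thurston need not depend on the group, as long as one stays in the principal orbit.

\begin{conjecture}
For every non-abelian finite simple group $Q$ and every $g\geq3$, the group $\Mod_g$ acts as the full alternating group on the orbit of $[u,v,1,\ldots,1]\in\cX_g(Q)$, where $u$ and $v$ generate $Q$.
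\end{conjecture}

\end{document}
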